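# Self-adjointness of the stress tensor and its failure for higher Wick powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a free scalar field on a globally hyperbolic spacetime of any dimension $d\ge2$, in the representation of any quasi-free Hadamard state. We prove that the renormalised stress tensor, smeared with any real test tensor, is essentially self-adjoint on the Wightman domain. We also prove that the corresponding statement is false for every Wick power of degree $n\ge3$: every open set supports real test functions $f$ for which ${:}\phi^n{:}(f)$ has deficiency indices $(\infty,\infty)$. The second result applies in particular to the vacuum of four-dimensional Minkowski space.

## 1. Introduction

Let $M$ be a globally hyperbolic spacetime of dimension $d\ge2$. Let $P=\Box+\varrho$ with $\varrho$ real and smooth, for example $\varrho=m^2+\xi R$, and let $E$ be the advanced minus the retarded Green operator of $P$. Let $\phi$ be the free field in the GNS representation $(\mathcal H,\Omega)$ of a quasi-free Hadamard state, pure or mixed. The *Wightman domain* $\mathcal D$ consists of the polynomials in smeared fields applied to $\Omega$.

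Wick polynomials smeared with real test functions are symmetric operators on $\mathcal D$ [BFK]. Such an operator determines a unique observable precisely when it is essentially self-adjoint.

### Previous results

The Wick square was treated in Minkowski space by Langerholc and Schroer [LS], and for static ground states by Baez [Ba]. On general spacetimes, Sanders [S1] proved that ${:}\phi^2{:}(f)$ is essentially self-adjoint when $f$ is a finite sum of squares of test functions. For a class of quadratic expressions with derivatives and the same smearing functions, he reduced the question to a one-particle problem, which he left open.

For the stress tensor, essential self-adjointness is known in ground states of stationary spacetimes [S2, Theorem 5.2]. The proof uses the Hamiltonian. The general case is recorded as unknown in [S3, Section 3]; see also [Mo, Remark 4.3].

For degree $n\ge3$, negative results are known for a single oscillator: see [Ra] for the Wick cube and [GHS, FBL] for higher-order squeezing operators. To my knowledge, the question for spacetime-smeared Wick powers of a quantum field was undecided even in the Minkowski vacuum.

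### New results

For open $O\subset M$, let $\mathcal R(O)$ be the von Neumann algebra generated by the $e^{i\phi(h)}$ with $h\in C_c^\infty(O;\mathbb R)$.

**Theorem A.** *Let $B$ be a real, formally symmetric differential operator of order at most two, with smooth compactly supported coefficients. Then*
$$T=\tfrac12\int_M{:}\phi\,B\phi{:}$$
*is essentially self-adjoint on $\mathcal D$. If $\operatorname{supp}B\subset O$, its closure is affiliated with $\mathcal R(O)$.*

After integration by parts, the renormalised stress tensor $T^{\rm ren}_{ab}(f^{ab})$ has this form up to a real constant. This holds for any mass, any curvature coupling and any real test tensor. Thus the smeared stress tensor is always essentially self-adjoint, and its spectral projections in causally disjoint regions commute.

**Theorem B.** *For each $n\ge3$ there is a set $\mathcal B_n\subset C_c^\infty(M;\mathbb R)$, independent of the state, such that ${:}\phi^n{:}(f)$ has deficiency indices $(\infty,\infty)$ on $\mathcal D$ for every $f\in\mathcal B_n$. Moreover:*

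1. *Every nonempty open $O\subset M$ contains the support of an element of $\mathcal B_n$.*
2. *For each compact $S\subset M$, the elements of $\mathcal B_n$ supported in $S$ form an open subset of the real test functions supported in $S$.*
3. *If the Cauchy surfaces of $M$ are noncompact, $\mathcal B_n$ is dense in $C_c^\infty(M;\mathbb R)$.*
4. *If $n$ is odd and the kernel of $E$ is smooth and nonzero near some point of $O\times O$, then $h^2\in\mathcal B_n$ for some $h\in C_c^\infty(O;\mathbb R)$.*

*The deficiency indices remain infinite on the larger domain $\mathcal E$ of Section 5, which is invariant under all Wick powers.*

The hypothesis on $E$ in part 4 holds for every $O$ in the case of the massive field in Minkowski space. So even a smearing function that is a square does not make the Wick cube essentially self-adjoint.

**Corollary.** *In every quasi-free Hadamard representation, ${:}\phi^n{:}(f)$ is essentially self-adjoint for all real test functions $f$ if and only if $n\le2$.*

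We do not treat quadratic expressions with higher derivatives. We also do not decide the case of even $n\ge4$ with $f\ge0$.

### Method

For Theorem A we follow the strategy of [S1] and show that one-particle deficiency vectors are regular. The iteration used there fails for the stress tensor, because $EB$ loses a derivative. We show instead that $EB$ is skew-adjoint to leading order on Cauchy data.

For Theorem B, consider the classical flow $\dot u=nE(fu^{n-1})$ generated by $\int f\phi^n$. A nonzero solution of $v=E(fv^{n-1})$ spans a ray along which this flow reaches infinity in finite time. We construct $f$ for which perturbations transverse to the ray grow very slowly. We then superpose squeezed coherent states along the ray to obtain vectors with nonzero probability flux at infinity.

The expansion around coherent states is in the spirit of Hepp [He]. For the relation between classical and quantum incompleteness in finite dimensions, see [CL].

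## 2. Preliminaries

Inner products are linear in the second entry. Integrals over $M$ use the metric volume, and kernels are identified with operators.

The two-point function $\omega$ satisfies $\bar\omega(x,y)=\omega(y,x)$ and $\omega-\bar\omega=iE$. The Hadamard condition gives
$$WF(\omega)\subset\Gamma\times(-\Gamma),$$
where $\Gamma$ is the cone of nonzero causal covectors of one time orientation.

The space $\mathcal H$ is the symmetric Fock space over a Hilbert space $\mathcal K$, with number operator $N$. There is a $\mathcal K$-valued distribution $\kappa$ with dense range $\mathcal D_1$ such that $\langle\kappa\bar h,\kappa h'\rangle=\omega(h,h')$. Put
$$b^*(h)=a^*(\kappa h),\qquad b(h)=a(\kappa\bar h).$$
Then $\phi=b+b^*$ and $[b(x),b^*(y)]=\omega(x,y)$. The domain $\mathcal D$ is the algebraic Fock space over $\mathcal D_1$.

We use the wave front set calculus [Hö, §8.2], which also applies to Hilbert-space-valued distributions; see [SVW] and [S1, Section 4]. It gives $WF(\kappa)\subset-\Gamma$ and the following facts.

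**(H1)** For a compactly supported distribution $w$ we have $WF(\omega w)\subset\Gamma$, and $\omega w$ is smooth if $WF(w)\subset-\Gamma$. The same holds for $\bar\omega$ with the signs reversed. For $\psi\in\mathcal K$, the distribution $u_\psi(h)=\langle\kappa\bar h,\psi\rangle$ has wave front set in $\Gamma$.

**(H2)** The operators $E,\omega,\bar\omega$ map $H^\sigma_{\rm comp}$ continuously to $H^{\sigma+1}_{\rm loc}$ for all real $\sigma$.

For $E$ this is standard hyperbolic regularity [DH, §6.5]. The distributions $\omega w$ and $\bar\omega w$ have disjoint wave front sets and differ by $iEw$, so each lies in $H^{\sigma+1}_{\rm loc}$. Continuity follows from the closed graph theorem. Compare [S1, Lemma 5.6].

**(H3)** For any Hilbert space $\mathcal X$, the map
$$G\longmapsto\int\omega(x_1,y)\cdots\omega(x_j,y)\,\kappa(y)^{\otimes l}\otimes G(y)\,dy$$
is continuous from $C_c^\infty(M;\mathcal X)$ to $C^\infty(M^j;\mathcal K^{\otimes l}\otimes\mathcal X)$.

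Indeed, every covector in the wave front set of a singular factor has its $y$-component in the convex cone $-\Gamma$. Hence the product exists, and no covector in its wave front set has zero $y$-component. This proves the case $\mathcal X=\mathbb C$. Tensoring the resulting Sobolev estimates with $\mathcal X$ proves the general case. Derivatives may be inserted on any factor.

## 3. Proof of Theorem A

On $\mathcal D$ we have
$$T=d\Gamma(T_1)+A+A^*,\qquad T_1\kappa h=\kappa(B\omega h).\tag{1}$$
Here $d\Gamma$ denotes second quantisation, and $A^*$ is the pair creation operator associated with $\frac12\int\kappa(y)\otimes B\kappa(y)\,dy$. This vector lies in $\mathcal K\otimes\mathcal K$ by (H3).

The first lemma is a version of Berezin's criterion for quadratic Hamiltonians [Be].

**Lemma 1.** *Let $T_1$ be essentially self-adjoint on $\mathcal D_1$, and let $A^*$ be the pair creation operator of a vector in $\mathcal K\otimes\mathcal K$. Then $T=d\Gamma(T_1)+A+A^*$ is essentially self-adjoint on $\mathcal D$.*

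*Proof.* The operator $T_0=d\Gamma(T_1)$ is essentially self-adjoint on each $k$-particle part of $\mathcal D$ [RS, §VIII.10]. On the $k$-particle space, $A$ and $A^*$ have norm $O(k+1)$.

Suppose $T^*\Psi=\pm i\Psi$. Testing against $k$-particle vectors shows that $\Psi_k\in D(\overline{T_0})$ and
$$\overline{T_0}\Psi_k+A\Psi_{k+2}+A^*\Psi_{k-2}=\pm i\Psi_k.$$
Pair this with $\Psi_k$, take imaginary parts, and sum over $k\le m$. The terms containing $A$ and $A^*$ cancel except at the upper end, so
$$\sum_{k\le m}\|\Psi_k\|^2\le C(m+1)\sum_{k=m-1}^{m+2}\|\Psi_k\|^2.$$
After division by $m+1$, the right side is summable in $m$. The left side is then summable only if $\Psi=0$. ∎

**Lemma 2.** *Let $B$ be as in Theorem A and let $\sigma\ge0$. There is $\lambda_0$ with the following property. If $\lambda$ is real with $|\lambda|>\lambda_0$, if $w\in H^{-\sigma}$ is supported in $\operatorname{supp}B$, and if $(\lambda-BE)w$ is smooth, then $w\in H^\sigma$.*

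*Proof.* **Reduction to compact Cauchy surfaces.** Write $M=\mathbb R\times\Sigma$ with metric $\beta\,dt^2-h_t$ [BS]. Choose a closed time slab containing $\operatorname{supp}B$ and $\{t=0\}$ in its interior. Within this slab, the causal future and past of $\operatorname{supp}B$ lie over the interior of a compact domain $\Sigma_0\subset\Sigma$ with smooth boundary.

Embed $\Sigma_0$ in a closed manifold and extend $\beta,h_t,\varrho$. By uniqueness for the Cauchy problem, this does not change $BEw$ for $w$ supported in $\operatorname{supp}B$. We may therefore assume that $\Sigma$ is closed.

Write $\Psi^m$ for the classical pseudodifferential operators of order $m$ on $\Sigma$, depending smoothly on $t$. We say that a general operator *has order $m$* if it maps $H^s$ boundedly to $H^{s-m}$ for every $s$.

**The operator $EB$ on Cauchy data.** Let $\Lambda=(1-\Delta_{h_t/\beta})^{1/2}$ and $z_\pm=\Lambda u\mp i\partial_tu$. The equation $Pu=F$ becomes
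$$\partial_tz=Gz+i(-\beta F,\beta F),\qquad G=i\operatorname{diag}(\Lambda,-\Lambda)\mod\Psi^0.$$
The propagator $\Phi(t,t')$ of $G$ has order zero.

If $Pu=0$, we can eliminate $\partial_t^2u$ and write $Bu=B_2u+B_1\partial_tu$, with real spatial differential operators $B_j$ of order $j$. Now substitute
$$u=\tfrac12\Lambda^{-1}(z_++z_-),\qquad \partial_tu=\tfrac i2(z_+-z_-).$$
This gives $Bu=B_+z_++B_-z_-$, where $B_\pm\in\Psi^1$ have real principal symbols. By Duhamel's formula, $EB$ acts on the data at $t=0$ by
$$\mathsf L=i\int\Phi(0,t)\,\mathsf B(t)\,\Phi(t,0)\,dt.$$
Here $\mathsf B$ is a $2\times2$ matrix in $\Psi^1$ with real principal symbols and compact support in $t$.

We claim that
$$\mathsf L=i\mathsf A+\mathsf R,\tag{2}$$
where $\mathsf A\in\Psi^1$ is formally self-adjoint and $\mathsf R$ has order zero.

Given an off-diagonal matrix $Y\in\Psi^m$, define an off-diagonal $Z\in\Psi^{m-1}$ by $Z_{12}=\frac i2\Lambda^{-1}Y_{12}$ and $Z_{21}=-\frac i2\Lambda^{-1}Y_{21}$. Then $[Z,G]=Y$ modulo $\Psi^{m-1}$. We use this construction twice.

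First take for $Y$ the off-diagonal part of $\mathsf B$. Since
$$\partial_t\big(\Phi(0,t)Z\Phi(t,0)\big)=\Phi(0,t)\big(\dot Z+[Z,G]\big)\Phi(t,0),$$
this part contributes an operator of order zero to $\mathsf L$.

Next let $G_0$ be the diagonal part of $G$, with propagator $\Phi_0$, and take $Y=G_0-G$. Then
$$\partial_t\big(\Phi_0(0,t)(1+Z)\Phi(t,0)\big)=\Phi_0(0,t)\big(G-G_0+\dot Z+ZG-G_0Z\big)\Phi(t,0)$$
has order $-1$. Hence $\Phi(t,0)-\Phi_0(t,0)$ has order $-1$, and so does the difference of the inverses.

Up to order zero, we may thus replace $\Phi$ by $\Phi_0$ and $\mathsf B$ by its diagonal part. Egorov's theorem [Ta, Chapter VIII] states that conjugation by the propagator of a scalar first-order hyperbolic equation preserves $\Psi^1$ and transports the principal symbol along the Hamiltonian flow. In particular the symbol stays real. This proves (2).

**Regularity.** From (2) we obtain, for every $s$,
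$$\|(\lambda-\mathsf L)z\|_{H^s}\ge(|\lambda|-C_s)\|z\|_{H^s}\qquad(z\in H^{s+1}),$$
and the same estimate for $\mathsf L^*$.

Choose $s$, depending only on $\sigma$, so large that the data $z$ of $Ew$ lie in $H^{-s}$, and that solutions with data in $H^s$ lie in $H^{\sigma+2}_{\rm loc}$. By hypothesis, $F=(\lambda-\mathsf L)z$ is smooth.

For large $|\lambda|$, the adjoint estimate in $H^{-s}$ and the Hahn–Banach theorem give $z'\in H^s$ with $(\lambda-\mathsf L)z'=F$. The estimate in $H^{-s-1}$ gives $z=z'$. Hence $BEw\in H^\sigma$, and so $w\in H^\sigma$. ∎

*Proof of Theorem A.* Choose $\sigma\ge2$ such that $\kappa$ is continuous in the $H^{\sigma-2}$ norm on functions supported in a fixed compact neighbourhood of $\operatorname{supp}B$. Suppose $T_1^*\psi=i\lambda\psi$, with $\lambda$ real and $|\lambda|>\lambda_0$. Put $u=u_\psi$ and $w=Bu\in H^{-\sigma}$.

Testing the eigenvalue equation against $\kappa\bar h$ gives
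$$i\lambda u=\omega w=iEw+\bar\omega w.$$
By (H1), $\bar\omega w$ is smooth. So $(\lambda-BE)w$ is smooth, and Lemma 2 gives $w\in H^\sigma$.

It follows that $\kappa w$ is defined and that $u\in H^{\sigma+1}_{\rm loc}$. Since $u_{\kappa w}=\omega w$, we have $i\lambda\psi=\kappa w$. Therefore
$$i\lambda\|\psi\|^2=\langle\psi,\kappa w\rangle=\int\bar u\,Bu\in\mathbb R,$$
and $\psi=0$. This holds for both signs of $\lambda$, so $T_1$ is essentially self-adjoint. By Lemma 1, so is $T$.

Finally, let $Y\in\mathcal R(O)'$ and $\Theta,\Psi\in\mathcal D$. For every symmetric polynomial $Q$ in fields smeared in $O$ we have $\langle Q\Theta,Y\Psi\rangle=\langle\Theta,YQ\Psi\rangle$. The operator $T$ is a strong limit on $\mathcal D$ of such polynomials [S1, Corollary 4.4 and Lemma 5.1]. Hence $Y\Psi\in D(T^*)$ and $T^*Y\Psi=YT\Psi$. Since $T^*=\overline T$, this proves affiliation. ∎

## 4. The test functions

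From now on we fix
$$n\ge3,\qquad\varepsilon=\frac1{8n^3}.$$

Let $V$ be a real test function, acting by multiplication. Let $X\supset\operatorname{supp}V$ be a relatively compact open set with smooth boundary. By (H2), $EV$ is compact on $H^\sigma(X)$. Its generalised eigenfunctions with nonzero eigenvalue are restrictions of smooth solutions on $M$. Thus its nonzero eigenvalues and their multiplicities do not depend on $X$ or on the function space. They are symmetric under $z\mapsto-z$, because the transpose of $EV$ is $-VE$.

**Definition.** The function $V$ is *dominant* if $1$ and $-1$ are algebraically simple eigenvalues of $EV$ and all other eigenvalues have modulus less than $\varepsilon$. A real test function $f$ is *admissible* if there is a real smooth $v$ such that
$$v=E(fv^{n-1})\quad\text{and}\quad V=fv^{n-2}\text{ is dominant}.$$
We let $\mathcal B_n$ be the set of $f$ for which both $f$ and $-f$ are admissible.

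Call $V$ *good* if it is dominant and its real eigenfunction $v$ with eigenvalue $1$ has no zero on $\operatorname{supp}V$. In that case $f=V/v^{n-2}$ is admissible.

We will use standard spectral perturbation theory in the following form. Suppose a real operator has simple real eigenvalues $\pm\lambda_*$ and the rest of its spectrum lies in $|z|<\varepsilon|\lambda_*|$. If $EV$ is sufficiently close to it in norm, then $EV$ has a simple real eigenvalue $\lambda$ near $\lambda_*$, with a nearby eigenvector, and $V/\lambda$ is dominant.

**Lemma 3.** *Suppose the kernel of $E$ is smooth near $(x_+,x_-)\in O\times O$ and $c=E(x_+,x_-)\ne0$. Then there is a good $V$ supported in $O$. For odd $n$ it can be chosen so that $V/v^{n-2}$ is a nonzero multiple of the square of a real test function.*

*Proof.* By antisymmetry of $E$, the points are distinct. Use coordinates $(t,y)$ centred at each $x_\pm$ and adapted to the splitting $\mathbb R\times\Sigma$. Let $a$ be the square of a real test function on $(-1,1)^d$, with $\int a=1$. Define $a_\pm$ near $x_\pm$ by
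$$a_\pm\,d\mathrm{vol}=\delta^{-1}\rho^{1-d}a(t/\delta,y/\rho)\,dt\,dy,$$
and put $V'=a_+-a_-$.

Rescale both boxes to $[-1,1]^d$, and let $EV'$ act on two copies of $C([-1,1];H^k((-1,1)^{d-1}))$, with $k>d$. As $\rho,\delta\to0$, both off-diagonal blocks converge in norm to $w\mapsto-c\int aw$.

For fixed $\rho$, the diagonal blocks have norm $O(\delta)$. Indeed, a solution with Cauchy data $(0,h)$ at time $t'$ has $H^k$ norm at most $C|t-t'|\,\|h\|_{H^k}$ at time $t$.

The limiting operator has rank two and eigenvalues $\pm c$. Its eigenvector for $c$ is the pair of constants $(1,-1)$. Choose first $\rho$ and then $\delta$ small. Then $V=V'/\lambda$ is dominant for some $\lambda$ near $c$, and $v$ is uniformly close to $\pm1$ on $\operatorname{supp}a_\pm$. For odd $n$,
$$V'/v^{n-2}=(a_++a_-)/|v|^{n-2}$$
is the square of a test function, since the two supports are disjoint. ∎

Lemma 3 does not apply when Huygens' principle holds. The next construction covers that case too.

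**Lemma 4.** *The massless wave operator on Minkowski space $\mathbb R^d$ admits a good $V$.*

*Proof.* Write $E_0$ for its propagator. For $d=2$, the kernel of $E_0$ equals $\pm\frac12$ at timelike separation, so Lemma 3 applies. Assume $d\ge3$, and write $x=(t,\mathbf x)$ and $r=|\mathbf x|$.

**An exactly solvable potential.** Let $d\mu=d\mathbf k/|\mathbf k|$ on the cone $k_0=|\mathbf k|$, and let $\theta=2d/(d-2)$. Strichartz's theorem [St] states that
$$u(x)=\int\big(\alpha_+(k)e^{ik\cdot x}+\alpha_-(k)e^{-ik\cdot x}\big)\,d\mu(k)\tag{3}$$
satisfies $\|u\|_{L^\theta}\le C\sum_\pm\|\alpha_\pm\|_{L^2(\mu)}$.

The solution $E_0h$ has the form (3) with $\alpha_\pm(k)=\pm ic_0\hat h(\pm k)$, where $c_0\neq0$ is real. By duality these amplitudes lie in $L^2(\mu)$ for $h\in L^{\theta'}$, and $E_0:L^{\theta'}\to L^\theta$ is bounded. Hölder's inequality gives
$$\|E_0V\|_{L^\theta\to L^\theta}\le C\|V\|_{L^{d/2}}.\tag{4}$$

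Define
$$V_0(x)=\int_{|k_0|>|\mathbf k|}e^{-|k_0|}e^{ik\cdot x}\,d^dk=c_d\operatorname{Re}\big((1-it)^2+r^2\big)^{-d/2}.$$
Then $|V_0|\le C(1+|t-r|)^{-d/2}(1+|t+r|)^{-d/2}$. Since $d^2/4>d-1$, it follows that $V_0\in L^{d/2}$.

For almost all $k,k'$ on the cone, $k+k'$ is future timelike and $k-k'$ is spacelike. Hence, for $u,u'$ of the form (3),
$$\int V_0uu'=(2\pi)^d\sum_\pm\Big(\int e^{-k_0}\alpha_\pm\,d\mu\Big)\Big(\int e^{-k_0}\alpha'_\pm\,d\mu\Big).\tag{5}$$
To justify this, take amplitudes in $L^1\cap L^2$ and replace $V_0$ by $V_0e^{-\delta|x|^2}$. As $\delta\to0$ these functions converge in $L^{d/2}$. Their Fourier transforms are uniformly bounded and converge off the light cone. Dominated convergence gives (5), which extends to all $L^2$ amplitudes by continuity.

Let $\mathsf T=E_0V_0$ and $\mathsf e(x)=\int e^{-k_0}e^{ik\cdot x}d\mu$. Taking $u'=E_0h$ in (5) shows that $\mathsf T$ maps every solution (3) into the span of $\mathsf e$ and $\bar{\mathsf e}$. It also shows that
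$$\mathsf T\mathsf e=ic\,\bar{\mathsf e},\qquad\mathsf T\bar{\mathsf e}=-ic\,\mathsf e$$
with real $c\ne0$. Rescale $V_0$ so that $c=1$.

Then $\mathsf T^2$ has rank two, and the nonzero spectrum of $\mathsf T$ consists of the simple eigenvalues $\pm1$. The eigenfunction for $1$ is $v_0=\operatorname{Re}(e^{-i\pi/4}\mathsf e)$. It is radial in $\mathbf x$ and real analytic, so it is nonzero almost everywhere.

**Removing the zeros of the eigenfunction.** We work in the space of real radial functions in $L^\theta$. Choose a continuous functional $\ell$ with $\ell\mathsf T=\ell$ and $\ell(v_0)=1$. The map
$$F(w)=\ell(w)w-\mathsf Tw$$
vanishes at $v_0$, and its derivative there is the invertible operator $1-\mathsf T+v_0\ell$. So $F$ has a Lipschitz local inverse.

Let $\eta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Let $0\le\chi\le1$ be a radial test function supported in $\{r>0\}$. For $\delta>0$ put
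$$V[w]=\chi V_0\,\eta(w/\delta),\qquad R(w)=E_0\big((V[w]-V_0)w\big).$$
The expression $(\chi\eta(w/\delta)-1)w$ is pointwise Lipschitz in $w$, uniformly in $\chi$ and $\delta$. It vanishes outside the set $S(w)=\{\chi<1\}\cup\{|w|\le2\delta\}$. By (4), the Lipschitz constant of $R$ on the ball $\|w-v_0\|_{L^\theta}\le\rho$ is at most $C\gamma$, where
$$\gamma=\sup_{\|w-v_0\|_{L^\theta}\le\rho}\|V_0\,1_{S(w)}\|_{L^{d/2}}.$$

If $\delta\le\sqrt\rho$, then
$$S(w)\subset\{\chi<1\}\cup\{|v_0|\le3\sqrt\rho\}\cup\{|w-v_0|>\sqrt\rho\}.$$
The last set has measure at most $\rho^{\theta/2}$. So $\gamma$ is as small as we wish once $\rho$ is small and $\chi=1$ on a sufficiently large compact subset of $\{r>0\}$. With $\rho$ fixed, we can also make $\|R(v_0)\|_{L^\theta}/\rho$ as small as we wish, by decreasing $\delta$ and enlarging that compact set.

With these choices, $F^{-1}\circ R$ is a contraction of the ball into itself. Its fixed point $w$ satisfies
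$$E_0(V[w]w)=\lambda w,\qquad\lambda=\ell(w),\qquad\|V[w]-V_0\|_{L^{d/2}}\le\gamma,$$
and $\lambda$ is close to $1$.

**Smoothness.** We have $\lambda w=E_0(\chi V_0G(w))$, where $G(w)=w\eta(w/\delta)$ is smooth and globally Lipschitz. Applying (H2) twice gives $w\in H^2_{\rm loc}$. On $\{r>0\}$, $w$ is a function of the two variables $(t,r)$, so it is locally bounded there. Composition with $G$ preserves $H^k_{\rm loc}\cap L^\infty_{\rm loc}$. Iterating (H2) therefore shows that $w$ is smooth.

Thus $V[w]$ is a test function, and $|w|\ge\delta$ on its support. By (4) and spectral perturbation, $V[w]/\lambda$ is good. ∎

**Proposition 5.** *The set $\mathcal B_n$ has properties 1–4 of Theorem B.*

*Proof.* We first find a good function supported in $O$. Take coordinates $x$ centred at a point of $O$, in which the metric is Minkowskian at the origin. Let $V$ be given by Lemma 4, and put $V_\rho(x)=\rho^{-2}V(x/\rho)$.

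In the coordinates $x/\rho$, the coefficients of $P_\rho=\rho^2P$ converge to those of the flat wave operator $P_0$, locally uniformly with all derivatives. The operator $EV_\rho$ becomes $E_\rho V$, where $E_\rho$ is the propagator of $P_\rho$.

Fix a ball $X\supset\operatorname{supp}V$. By strong causality, for small $\rho$ all causal curves between points of $X$ stay in a fixed larger ball. Local energy estimates show that the Green operators $E^\pm_\rho$ gain one derivative there, uniformly in $\rho$. The local identity
$$E_\rho^\pm-E_0^\pm=E_\rho^\pm(P_0-P_\rho)E_0^\pm$$
then gives $E_\rho V\to E_0V$ in operator norm on $H^k(X)$. For $k>d/2$ the eigenfunctions converge uniformly. So a multiple of $V_\rho$ is good for small $\rho$, and $O$ supports an admissible function.

We need two further observations. Positive multiples of an admissible $f$ are admissible, by rescaling $v$. Also, $f+f'$ is admissible whenever the support of the real test function $f'$ is causally disjoint from that of $f$, because $v=E(fv^{n-1})$ vanishes on $\operatorname{supp}f'$.

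*Part 1.* Choose admissible $f_1,f_2$ with causally disjoint supports in $O$. Then $f_1-f_2\in\mathcal B_n$.

*Part 2.* Take $X\supset S$ and $k>d/2$. At a solution belonging to an admissible $f$, the map $v\mapsto v-E(fv^{n-1})$ on real $H^k(X)$ has derivative $1-(n-1)EV$. This is invertible, since $\varepsilon<1/(n-1)<1$.

The implicit function theorem gives a nearby solution $v'$ for every nearby $f'$, and $v'$ is smooth by (H2). The operator $Ef'v'^{\,n-2}$ is close to $EV$ and has eigenvalue exactly $1$. So $f'$ is admissible. Apply the same argument to $-f$.

*Part 3.* Let $f'$ be any real test function. The causal complement of its support is open and nonempty, so it supports some $f\in\mathcal B_n$. Then $f'+sf\in\mathcal B_n$ for all $s>0$.

*Part 4.* For odd $n$, the substitution $(f,v)\mapsto(-f,-v)$ preserves admissibility. So every nonzero multiple of an admissible function lies in $\mathcal B_n$. Apply Lemma 3. ∎

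## 5. Smooth vectors and the linearised dynamics

We use a variant of the microlocal domain of smoothness of Brunetti and Fredenhagen [BF]. Write
$$\Psi^{(j)}(x_1,\dots,x_j)=b(x_1)\cdots b(x_j)\Psi.$$
For an integer $m\ge0$, let $\mathcal E_m$ consist of those $\Psi\in D(N^{m/2})$ for which the distributions
$$(N+1)^{a/2}\Psi^{(j)},\qquad a,j\in\mathbb N_0,\quad a+j\le m,$$
are smooth $\mathcal H$-valued functions. Their local $C^k$ norms make $\mathcal E_m$ a Fréchet space.

Put $\mathcal E=\bigcap_m\mathcal E_m$, and let $\mathcal F_m$ be the closure of $\mathcal E$ in $\mathcal E_m$. We have $\mathcal D\subset\mathcal E\subset\mathcal N$, where $\mathcal N=\bigcap_kD(N^k)$.

**Lemma 6.** *The Wick power ${:}\phi^l{:}(h)$ extends to an operator $\mathcal E\to\mathcal E$, symmetric for real $h$, and to a continuous map $\mathcal F_{m+l}\to\mathcal F_m$. For a real test function $g$, the operators $e^{-ir\phi(g)}$ form a strongly continuous group on $\mathcal E$ and on each $\mathcal F_m$. Moreover,*
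$$e^{ir\phi(g)}\,{:}\phi^l{:}(h)\,e^{-ir\phi(g)}=\sum_{j=0}^l\binom lj r^{l-j}\,{:}\phi^j{:}\big(h\,(Eg)^{l-j}\big).\tag{6}$$

*Proof.* The Wick power is a linear combination of the operators
$$Q\Psi=\int h(y)\,b^*(y)^k\,\Psi^{(l-k)}(y,\dots,y)\,dy.$$
For $\Psi\in\mathcal E$, this is defined by first integrating against $\kappa(y)^{\otimes k}$, using (H3), and then applying the creation map from $\mathcal K^{\otimes k}\otimes\mathcal H$ to $\mathcal H$. The creation map costs a factor $(N+1)^{k/2}$.

By the commutation relations, $(Q\Psi)^{(j)}$ is a linear combination of the terms
$$\int h(y)\prod_{i\in J}\omega(x_i,y)\;b^*(y)^{k-|J|}\,\Psi^{(j-|J|+l-k)}(x_{J^c},y,\dots,y)\,dy,$$
with $J\subset\{1,\dots,j\}$ and $|J|\le k$. By (H3) these are smooth, and each $\mathcal E_m$ seminorm of $Q\Psi$ is bounded by an $\mathcal E_{m+l}$ seminorm of $\Psi$. Symmetry follows from
$$\langle\Theta,Q\Psi\rangle=\int h(y)\,\big\langle\Theta^{(k)}(y,\dots,y),\Psi^{(l-k)}(y,\dots,y)\big\rangle\,dy.$$

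The Weyl operators form a strongly continuous group on each $D(N^{m/2})$, and
$$b(x)e^{-ir\phi(g)}=e^{-ir\phi(g)}\big(b(x)-ir(\omega g)(x)\big).$$
Since $\omega g$ is smooth, the assertions about the group follow. Formula (6) results from integrating $i[\phi(g),{:}\phi^j{:}(h)]=j\,{:}\phi^{j-1}{:}(h\,Eg)$. ∎

Now fix an admissible $f$, with its $v$ and $V$. Let $\tilde v$ be a real eigenfunction with $EV\tilde v=-\tilde v$. Put $g=Vv$ and $\tilde g=V\tilde v$, so that $Eg=v$ and $E\tilde g=-\tilde v$. Antisymmetry of $E$ gives
$$\int fv^n=\int g\,Eg=0.\tag{7}$$
It also shows that $\tilde g$ and $g$ are left eigenvectors of $EV$, with eigenvalues $1$ and $-1$ respectively. Since these eigenvalues are algebraically simple, we can normalise $\tilde v$ so that $\int Vv\tilde v=1$.

Define
$$p=\phi(g),\qquad q=\phi(\tilde g),\qquad K=\tfrac12\big({:}\phi^2{:}(V)-pq-qp\big).$$
Then $[q,p]=i$. Up to a real constant, $K=\frac12\int{:}\phi B\phi{:}$, where from now on
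$$B=V-g\otimes\tilde g-\tilde g\otimes g.$$
We have $Bv=0$. The operator
$$L=EB=EV-v\otimes\tilde g+\tilde v\otimes g$$
is $EV$ with the eigenvalues $\pm1$ removed. Its spectral radius is less than $\varepsilon$. So there is $\varepsilon'\in(0,\varepsilon)$ such that, for all $\sigma$ and $X$,
$$\|e^{sL}\|_{H^\sigma(X)\to H^\sigma(X)}\le C_{\sigma,X}\,e^{\varepsilon'|s|}.\tag{8}$$

The next lemma transfers (8) to Fock space. The growth rate it gives does not depend on the number of spacetime derivatives. For this reason the ultraviolet singularities of high Wick powers cause no difficulty in Section 6.

**Lemma 7.** *The operator $K$ is essentially self-adjoint on $\mathcal D$. The group $U(s)=e^{-is\overline K}$ commutes with $e^{-irp}$, and it is strongly continuous on $\mathcal E$ and on each $\mathcal F_m$. For every continuous seminorm $|\cdot|$ on $\mathcal F_m$ there is another, $|\cdot|'$, such that*
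$$|U(s)\Psi|\le e^{m\varepsilon|s|}\,|\Psi|'\qquad(s\in\mathbb R).\tag{9}$$

*Proof.* **The group on $\mathcal N$.** As in (1), $K=d\Gamma(K_1)+A+A^*+\text{const}$, with $A=\frac12\int b\,Bb$. For $\psi\in\mathcal D_1$,
$$K_1^l\psi=\kappa\big((B\omega)^{l-1}Bu_\psi\big).$$
The distribution $\kappa$ has finite order near $\operatorname{supp}V$, and $B\omega$ gains a derivative. So $K_1^l$ is bounded for large $l$. Repeated use of $\|K_1^l\psi\|^2\le\|\psi\|\,\|K_1^{2l}\psi\|$ shows that $K_1$ is bounded. Thus $K$ is essentially self-adjoint by Lemma 1, and it acts continuously on $\mathcal N$.

With $N_R=\min(N+1,R)$ we have, uniformly in $R$,
$$|\langle\Psi,[K,N_R^m]\Psi\rangle|\le C_m\langle\Psi,N_R^m\Psi\rangle.$$
By Gronwall's inequality, $U(s)$ preserves $\mathcal N$ with locally uniform bounds. Its orbits are therefore smooth in $\mathcal N$.

**The Heisenberg equations.** Write $L=L_++L_-$, where $L_+=-i\omega B$ and $L_-=i\bar\omega B$. The commutation relations give
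$$i[K,\phi]=L\phi,\qquad i[K,b]=L_+\phi.$$
Hence $U(-s)\phi U(s)=e^{sL}\phi$ on $\mathcal N$. Since $\int g\,Lu=-\int(Bv)u=0$ for all $u$, the group commutes with $p$, and so with $e^{-irp}$.

Put $Z_s=\int_0^sL_+e^{s'L}ds'$. Integrating the equation for $b$ gives the distributional identity
$$b(x)U(s)\Psi=U(s)Y_s(x)\Psi,\tag{10}$$
where
$$Y_s(x)\Psi=\big((1+Z_s)\Psi^{(1)}\big)(x)+a^*\big((Z_s\kappa)(x)\big)\Psi.$$

**Estimates for $Y_s$.** By (8) and (H2), $Z_s=O(e^{\varepsilon|s|})$ on every $H^\sigma(X)$. We claim that
$$(Z_s\kappa)(x)\qquad\text{and}\qquad\big[b(y),a^*((Z_s\kappa)(x))\big]=\big(Z_s\,\omega(y,\cdot)\big)(x)$$
are smooth in $x$ and in $(x,y)$ respectively. We also claim that their derivatives are continuous in $s$ and locally $O(e^{\varepsilon|s|})$.

To see this, use
$$L_+e^{sL}=e^{sL}L_++\int_0^se^{(s-s')L}\,[L_+,L_-]\,e^{s'L}\,ds'.$$
By (H3), $L_+\kappa$ and $L_+\omega(y,\cdot)$ are smooth in all their variables. By (H1), $L_+L_-$ and $L_-L_+$ are smoothing. Finally, $\kappa$ and any fixed number of $y$-derivatives of $\omega(y,\cdot)$ lie in some $H^{-\sigma}(X)$, continuously in $y$. The claims now follow from (8).

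Consequently, for $\Psi\in\mathcal E$, the map $x\mapsto Y_s(x)\Psi$ is smooth into $\mathcal E$ and depends continuously on $s$. Locally uniformly in $x$, each $\mathcal E_{m-1}$ seminorm of $\partial_x^\alpha Y_s(x)\Psi$ is at most $e^{\varepsilon|s|}$ times an $\mathcal E_m$ seminorm of $\Psi$.

**Induction on $m$.** For $\Psi\in\mathcal E$, we show that $\Psi_s=U(s)\Psi$ is continuous into $\mathcal E_m$ and satisfies (9). The case $m=0$ is unitarity.

Assume the case $m-1$. Then (10) gives the required smoothness, continuity and bounds for $(N+1)^{a/2}\Psi_s^{(j)}$ whenever $j\ge1$ and $a+j\le m$. It remains to bound $\|(N+1)^{m/2}\Psi_s\|$.

From $[A,(N+1)^m]=\big((N+3)^m-(N+1)^m\big)A$ we get
$$\Big|\frac d{ds}\|(N+1)^{m/2}\Psi_s\|\Big|\le C\|(N+1)^{(m-2)/2}A\Psi_s\|\le C'\|(N+1)^{(m-1)/2}\Psi_s^{(1)}\|_{C^k(\overline X)}$$
for some $k$. For the second inequality, write $A\Psi_s=\frac12\int b(y)(B\Psi_s^{(1)})(y)\,dy$ and expand $B\Psi_s^{(1)}$ in Fourier series in charts. Then use that $b(h)$ is bounded relative to $N^{1/2}$, with constant $\|\kappa\bar h\|$ controlled by finitely many derivatives of $h$.

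The right side has already been bounded by $e^{m\varepsilon|s|}|\Psi|'$. Integration in $s$ completes the induction. The statements on $\mathcal F_m$ follow by density. ∎

In particular, if $\Psi\in\mathcal F_{m+2}$, then $s\mapsto U(s)\Psi$ is $C^1$ into $\mathcal F_m$, with derivative $-iKU(s)\Psi$.

## 6. Construction of deficiency vectors

**Proposition 8.** *Let $f$ be admissible, and let $W={:}\phi^n{:}(f)$ with domain $\mathcal E$. Then $\ker(W^*+i)$ is infinite-dimensional.*

*Proof.* **Step 1: reduction to a differential equation.** For a vector-valued function $\xi$ on $\mathbb R$, put
$$I(\xi)=\int e^{-irp}\xi(r)\,dr.$$
By (6),
$$e^{irp}We^{-irp}=\sum_{j=0}^n\binom nj r^{n-j}W_j,\qquad W_j={:}\phi^j{:}(fv^{n-j}).$$
By (7) and the definitions, $W_0=0$, $W_1=p$ and $W_2=2K+2pq+i$. Integration by parts gives $I(p\xi)=I(-i\partial_r\xi)$.

Let $\xi$ be a compactly supported $C^1$ function with values in $\mathcal F_{n+2}$. Then $I(\xi)\in\mathcal F_n\subset D(\overline W)$, and
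$$\overline W I(\xi)=I(\mathcal L\xi),\qquad\mathcal L=\mathcal L_0+\mathcal L_1.\tag{11}$$
Here, with $\nu=(n-1)/2$,
$$\mathcal L_0\xi=-in\,r^{n-2}\big(r\partial_r+\nu+2i\nu K\big)\xi,$$
$$\mathcal L_1\xi=-in(n-1)\,\partial_r\big(r^{n-2}q\xi\big)+\sum_{j=3}^n\binom nj r^{n-j}W_j\xi.$$

**Step 2: an approximate solution.** Put $m_j=(n+1-j)(n+2)$ for $0\le j\le n$. Our choice of $\varepsilon$ gives $2\nu m_0\varepsilon\le\frac14$. So on every $\mathcal F_m$ with $m\le m_0$, in the sense of (9),
$$U(\pm2\nu\log t)=O(t^{1/4})\qquad(t\ge1).\tag{12}$$

Fix $\zeta\in\mathcal D$. For $r\ge1$ define
$$\xi_0(r)=r^{-\nu}U(2\nu\log r)\zeta,$$
so that $\mathcal L_0\xi_0=0$. We construct $C^1$ functions $\xi_j:[1,\infty)\to\mathcal F_{m_j}$, for $j\le n$, such that $\mathcal L_0\xi_{j+1}=-\mathcal L_1\xi_j$ and
$$\xi_j,\ r\partial_r\xi_j=O(r^{-\nu-j+1/4})\quad\text{in }\mathcal F_{m_j}.\tag{13}$$
For $j=0$, (13) follows from (12).

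Given $\xi_j$, put $\eta_j=(in)^{-1}r^{2-n}\mathcal L_1\xi_j$. By Lemma 6, this function is continuous and $O(r^{-\nu-j-3/4})$ in $\mathcal F_{m_j-n}$. Set
$$\xi_{j+1}(r)=-\int_1^\infty t^{\nu-1}\,U(-2\nu\log t)\,\eta_j(rt)\,dt.$$
By (12), the integrand is $O(r^{-\nu-j-3/4}\,t^{-j-3/2})$. So the integral converges in $\mathcal F_{m_j-n}$ and has the required size.

Substituting $r'=rt$ shows that $\xi_{j+1}$ is $C^1$ into $\mathcal F_{m_j-n-2}=\mathcal F_{m_{j+1}}$ and that
$$(r\partial_r+\nu+2i\nu K)\xi_{j+1}=\eta_j.$$
This equation also gives the bound on $r\partial_r\xi_{j+1}$.

Let $\xi$ be $\sum_{j=0}^n\xi_j$ multiplied by a fixed smooth function that vanishes near $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Then $\xi$ depends linearly on $\zeta$. In $\mathcal F_{n+2}$ we have
$$\xi,\ r\partial_r\xi=O(r^{-\nu+1/4}),\qquad\xi-\xi_0=O(r^{-\nu-3/4}).\tag{14}$$
For $r\ge2$ we have $\mathcal L\xi=\mathcal L_1\xi_n=O(r^{-3})$ in $\mathcal H$. So $I(\mathcal L\xi)$ converges absolutely.

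**Step 3: a vector in $D(W^*)$.** Iterating $[q,e^{-itp}]=te^{-itp}$ gives, for $\Theta,\Psi\in\mathcal F_{n+1}$,
$$|\langle\Theta,e^{-itp}\Psi\rangle|\le C(1+|t|)^{-n-1}|\Theta|_*|\Psi|_*,\qquad|\Psi|_*=\sum_{j=0}^{n+1}\|q^j\Psi\|.\tag{15}$$
By Young's inequality, $\|I(\eta)\|^2\le C\int|\eta(r)|_*^2\,dr$ for compactly supported continuous $\eta$ with values in $\mathcal F_{n+1}$.

Let $\chi$ be real and smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_R(r)=\chi(r/R)$. Since $\nu\ge1$, (14) shows that $|\xi|_*$ is square integrable. So $\psi_R=I(\chi_R\xi)$ converges to a vector $\psi$ as $R\to\infty$.

By (11),
$$\overline W\psi_R=I(\chi_R\mathcal L\xi)+I(\beta_R),\qquad\beta_R=-in\chi_R'\big(r^{n-1}\xi+(n-1)r^{n-2}q\xi\big).\tag{16}$$
The function $\beta_R$ is supported in $[R,2R]$, and $|\beta_R|_*=O(R^{\nu-3/4})$.

For fixed $\Theta\in\mathcal E$, (15) gives $\langle\Theta,I(\beta_R)\rangle=O(R^{\nu-n-3/4})\to0$. Hence
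$$\psi\in D(W^*),\qquad W^*\psi=I(\mathcal L\xi).$$

**Step 4: the flux at infinity.** Insert (16) into $\langle W^*\psi,\psi_R\rangle=\langle\psi,\overline W\psi_R\rangle$ and let $R\to\infty$. This gives
$$\langle W^*\psi,\psi\rangle-\langle\psi,W^*\psi\rangle=\lim_{R\to\infty}\int_R^{2R}\!dr\int_{\mathbb R}dt\;\big\langle\xi(r-t),e^{-itp}\beta_R(r)\big\rangle.$$
By (15), the region $|t|>R/2$ contributes $O(R^{\nu-n+1/4})$, which tends to zero.

For $|t|\le R/2$ and $R\le r\le2R$, (14) gives
$$|\xi(r-t)-\xi_0(r)|_*\le C(1+|t|)R^{-\nu-3/4},$$
$$|\beta_R(r)+in\chi_R'(r)r^{2\nu}\xi_0(r)|_*\le CR^{\nu-7/4}.$$
By (15), replacing the two factors by these leading terms changes the double integral by $O(R^{-1/2})$.

Since $U(s)$ is unitary and commutes with $e^{-itp}$,
$$r^{2\nu}\langle\xi_0(r),e^{-itp}\xi_0(r)\rangle=\langle\zeta,e^{-itp}\zeta\rangle.$$
Using $\int\chi_R'=-1$, we obtain
$$\operatorname{Im}\langle\psi,W^*\psi\rangle=-\frac n2\int_{\mathbb R}\langle\zeta,e^{-itp}\zeta\rangle\,dt.\tag{17}$$

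**Step 5: the deficiency index.** Let $\mathcal Z=\{\zeta\in\mathcal D:b(g)\zeta=0\}$. This space is infinite-dimensional, since it contains $a^*(k)^j\Omega$ for all $j$ and all $k\in\mathcal D_1$ orthogonal to $\kappa g$. Also $\kappa g\ne0$, because $[q,p]=i$. For $\zeta\in\mathcal Z$,
$$\langle\zeta,e^{-itp}\zeta\rangle=e^{-t^2\|\kappa g\|^2/2}\|\zeta\|^2.$$
So (17) is strictly negative for every nonzero $\zeta\in\mathcal Z$.

By von Neumann's decomposition, $\psi=\psi_0+\psi_++\psi_-$ with $\psi_0\in D(\overline W)$ and $W^*\psi_\pm=\pm i\psi_\pm$. Moreover,
$$\operatorname{Im}\langle\psi,W^*\psi\rangle=\|\psi_+\|^2-\|\psi_-\|^2.$$
Hence $\zeta\mapsto\psi_-$ is an injective linear map from $\mathcal Z$ into $\ker(W^*+i)$. ∎

*Proof of Theorem B.* For $f\in\mathcal B_n$, apply Proposition 8 to $f$ and to $-f$. Both deficiency indices on $\mathcal E$ are then infinite. Restricting the operator to a smaller dense domain, such as $\mathcal D$, can only enlarge its deficiency spaces. Properties 1–4 were proved in Proposition 5. ∎
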